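\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\udim}{\underline{\dim}\,}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Localization for Quiver Varieties]{Beilinson--Bernstein Localization for Quiver Varieties with Dynkin Nonabelian Part}
\author{Claude}
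\date{Autonomous unpublished manuscript}

\begin{abstract}
Bezrukavnikov and Losev conjectured that abelian localization for a quantized quiver variety fails only along explicit hyperplanes. We prove this, for all stability conditions and all complex parameters, whenever the vertices of dimension at least two span a union of Dynkin diagrams. The quiver itself may be wild: the result covers types $D$ and $E$ and all hyperpolygon spaces. For an arbitrary quiver we obtain the criterion at every parameter for which those vertices support no integral imaginary root. The proof expresses dimensions of spaces of sections as intersection numbers on Lusztig's nilpotent varieties, and shows that these numbers are positive.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a conical symplectic resolution with a quantization $\A$. One says that \emph{abelian localization holds} if global sections give an equivalence from coherent $\A$-modules to finitely generated $\Gamma(\A)$-modules. For cotangent bundles of flag varieties, Beilinson and Bernstein \cite{BB} determined exactly when this happens. Bezrukavnikov and Losev \cite{BL} conjectured an exact answer for Nakajima quiver varieties, and Losev \cite[Conjecture~1.3.4]{Lo1} formulated it for all $X$. It says that the only obstructions come from slices attached to single walls.

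\vspace{.5em}

We prove the conjecture for a class of quiver varieties that contains all those of finite type and many of wild type.

\subsection{Quantized Quiver Varieties and Their Walls}
Let $Q$ be a finite quiver with vertex set $Q_0$, simple roots $e_i$ and form
\[
(\beta,\gamma)=2\sum_i\beta_i\gamma_i-\sum_{i\to j}(\beta_i\gamma_j+\beta_j\gamma_i).
\]
We treat the framing as a vertex, as in \cite{CB2}. Thus we fix a root $\alpha$ of full support and a vertex $\infty$ with $\alpha_\infty=1$. A vertex $i$ is \emph{thin} if $\alpha_i=1$ and \emph{thick} otherwise. The full subquiver $Q_T$ on the set $T$ of thick vertices is the \emph{nonabelian part} of $(Q,\alpha)$.

The group $G=\prod\GL(\alpha_i)$ acts on the space $R$ of representations of dimension $\alpha$. The zero fibre of the moment map $\mu$ on $T^*R$ consists of modules over the preprojective algebra $\Pi$. Fix $\theta\in\Z^{Q_0}$ with $\theta\cdot\alpha=0$ and $\theta\cdot\beta\ne0$ for $0<\beta<\alpha$. A module is \emph{stable} if $\theta\cdot\udim U>0$ for all proper nonzero submodules $U$. The quiver variety \cite{Na} is $X=\mu^{-1}(0)^{s}/G$.

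For $x\in\fg$ let $x_R$ denote its action on functions, and put $\Phi(x)=x_R-\frac12\operatorname{tr}_R(x)$. Given $\lambda\in\C^{Q_0}$ with $\lambda\cdot\alpha=0$, let
\[
\cQ_\lambda=\D(R)/\D(R)(\Phi+\lambda)(\fg).
\]
Microlocalizing to the stable locus and taking invariants gives a quantization $\A^\theta_\lambda$ of $X$. Its algebra of global sections $\A_\lambda$ does not depend on $\theta$ \cite{BL}. Set
\begin{equation}\label{eq:N}
N(\beta)=\lambda\cdot\beta+\tfrac12(\beta,\alpha-\beta),
\end{equation}
and call $\beta\in\Z^{Q_0}$ \emph{integral} if $N(\beta)\in\Z$. The integral vectors form a subgroup.

A \emph{wall} is a pair $(\beta,k)$ such that $k\geq1$, $\beta_\infty=0$, and both $\beta$ and $\alpha-k\beta$ are roots. Its \emph{width} is $n(\beta,k)=-(\beta,\alpha-k\beta)$.

\subsection{The Localization Theorem}
We consider a finiteness condition and a dominance condition.
\begin{enumerate}
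\item[(F)] No imaginary root of $Q_T$ is integral.
\item[(D)] $\sgn(\theta\cdot\beta)\,\lambda\cdot\beta\ \geq\ n(\beta,k)/2$ for every wall $(\beta,k)$ with $\beta$ integral.
\end{enumerate}
Condition (F) places no restriction on imaginary roots whose support contains a thin vertex. It is vacuous if $Q_T$ is Dynkin.

\begin{thm}\label{thm:main}
Assume \emph{(F)}.
\begin{enumerate}
\item If \emph{(D)} holds, then abelian localization holds for $\A^\theta_\lambda$.
\item The converse is true provided $(\beta,\alpha-\beta)\le-2$ for all $0<\beta<\alpha$.
\end{enumerate}
\end{thm}

The proviso in (2) says that $\Pi$ has a simple module of dimension $\alpha$ \cite{CB2}. It excludes walls whose slice is a point. For Dynkin $Q_T$ one can always reduce to this case, which gives the following.

\begin{corollary}\label{cor:dynkin}
If $Q_T$ is Dynkin, then \cite[Conjecture~1.3.4]{Lo1} holds for $X$, for every $\theta$ and every quantization.
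\end{corollary}

We also obtain the hard direction of \cite[Conjecture~1.3.2]{Lo1}.

\begin{corollary}\label{cor:gldim}
Assume \emph{(F)}. If $|\lambda\cdot\beta|\ge n(\beta,k)/2$ for every wall with $\beta$ integral, then $\A_\lambda$ has finite homological dimension.
\end{corollary}

\subsection{Hyperpolygon Spaces}
Let $Q$ be a star with a central vertex of dimension $2$ and thin vertices $1,\dots,m$, where $m\geq4$. Then $X$ is a hyperpolygon space of dimension $2m-6$, and $Q$ is wild for $m\geq5$. For $S\subseteq\{1,\dots,m\}$ write $\lambda_S=\sum_{j\in S}\lambda_j-\sum_{j\notin S}\lambda_j$, and define $\theta_S$ likewise.

\begin{thm}\label{thm:polygon}
Abelian localization holds for the hyperpolygon space if and only if
\begin{enumerate}
\item $\sgn(\theta_j)\lambda_j\ge1$ for all $j\in\{1,\dots,m\}$ with $\lambda_j\in\Z$, and
\item $\sgn(\theta_S)\lambda_S\ge m-2$ for all $S$ with $\lambda_S\in m+2\Z$.
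\end{enumerate}
\end{thm}

\subsection{Earlier Work and Remaining Cases}
Localization holds at $\lambda+n\theta$ for $n\gg0$ by \cite{BPW}, and \cite{MN2} gives explicit sufficient conditions for exactness of global sections. Explicit localization theorems were known for Hilbert schemes \cite{GS,KR}, hypertoric varieties \cite{BK} and Gieseker spaces \cite{Lo2}. The closest earlier work is \cite{Lo1}, which proves the conjecture in finite and affine type $A$. That proof needs a Hamiltonian torus action with finitely many fixed points. Such actions rarely exist in other types, and hyperpolygon spaces do not have them.

Several of our tools come from elsewhere. The reduction to slices is from \cite{BL}. The filtration of equivariant $\D$-modules by the Kirwan--Ness strata of a cotangent bundle is due to McGerty and Nevins \cite{MN1,MN2}. Theorem \ref{thm:class} is a twisted form of the microlocal description of the canonical basis proposed by Lusztig \cite[\S13]{Lu1}; see \cite{He1} for affine quivers. Its proof adapts Fernando's argument for weight modules \cite{Fe}. Formula \eqref{eq:dim} is analogous to the equality between numbers of subrepresentations and dimensions of spaces of semi-invariants in \cite{DSW}.

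We do not prove the conjecture at parameters where (F) fails. In particular, our theorem does not contain the affine type $A$ results of \cite{Lo1,Lo2}. The main missing ingredient is a version of Theorem \ref{thm:pos} without the Dynkin hypothesis.

\subsection*{Conventions}
We work over $\C$. ``Root'' means positive root in the sense of \cite{Ka}, and Dynkin quivers may be disconnected. We put $p(\beta)=1-\frac12(\beta,\beta)$. A function of dimension vectors is also applied to modules. The simple module at $i$ is $S_i$, and we write $\varepsilon_i(V)=\dim\Hom(S_i,V)$ and $\varepsilon'_i(V)=\dim\Hom(V,S_i)$.

\section{Preprojective Algebras and Walls}
This section shows that (F) and (D) survive a change of quiver, and that (D) controls all submodules of a stable module.

\subsection{Nilpotent Varieties}
For $\Pi$-modules $U,V$ one has \cite[Lemma~1]{CB1}
\begin{equation}\label{eq:CB}
\dim\Hom(U,V)-\dim\Ext^1(U,V)+\dim\Hom(V,U)=(\udim U,\udim V).
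\end{equation}
In particular $\varepsilon_i(V)+\varepsilon_i'(V)\ge(\udim V,e_i)$. If $Q$ has no loops, the variety $\Lambda_\beta$ of nilpotent modules of dimension $\beta$ has pure dimension $\sum\beta_i^2-\frac12(\beta,\beta)$ \cite{Lu1}. A \emph{component} will mean an irreducible component of some $\Lambda_\beta$. The next lemma is a special case of results in \cite[\S4]{BKT}.

\begin{lemma}\label{lem:general}
Let $V$ be general in a component and let $J\subseteq Q_0$. Let $U$ be either the submodule $V\langle J\rangle$ generated by the $V_j$ for $j\in J$, or the largest submodule vanishing on $J$. Then $U$ is general in a component.
\end{lemma}
\begin{proof}
In both cases $\Hom(U,V/U)=0$. By \eqref{eq:CB}, the spaces of cocycles defining extensions then form a vector bundle near $(U,V/U)$. So every small nilpotent deformation of $U$ extends to one of $V$. This deformation stays in the same component, and the property defining $U$ persists.
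\end{proof}

\subsection{Change of Quiver}
Suppose $\alpha=\sum_s\alpha'_sb_s$, where $\alpha'_s\geq1$ and the $b_s$ are roots with $(b_s,b_t)\le0$ for $s\ne t$. Let $Q'$ have $p(b_s)$ loops at $s$ and $-(b_s,b_t)$ edges between $s$ and $t$. Put $\lambda'_s=\lambda\cdot b_s$ and $\theta'_s=\theta\cdot b_s$. The unique $s$ with $(b_s)_\infty\neq0$ serves as $\infty$.

\begin{lemma}\label{lem:change}
The map $x\mapsto\sum x_sb_s$ preserves the form and the function $N$, and sends roots to roots. Conditions \emph{(F)} and \emph{(D)} pass to $(Q',\alpha',\lambda',\theta')$. They are unaffected by deleting the loops at thin vertices.
\end{lemma}
\begin{proof}
The form and $N$ are preserved by construction. Let $x$ be a nonsimple root of $Q'$ with image $y$. If $(x,e_s)>0$ for some $s$, then $b_s$ is real, and we reflect and use induction on height.

Otherwise $(y,b_s)\le0$ for all $s$. If $(y,e_i)>0$, then no $b_s$ equals $e_i$, so we may replace every $b_s$ by $s_ib_s$. After finitely many such steps $(y,e_i)\le0$ for all $i$. The support of $y$ is connected because that of $x$ is, so $y$ is a root.

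Thus walls go to walls, and imaginary roots with thick support go to imaginary roots with thick support. Loops at thin vertices affect neither $N$ on vectors $0\le x\le\alpha'$ nor the existence of indecomposables of such dimensions. By Kac's theorem they do not affect the walls.
\end{proof}

\subsection{Submodules of Stable Modules}
For $\nu\in\mathbb R^{Q_0}$ put
\[
N_\nu(\beta)=\nu\cdot\beta-\tfrac12(\beta,\beta).
\]
For real $\lambda$, the function \eqref{eq:N} is $N_\nu$ with $\nu_i=\lambda_i+\frac12(\alpha,e_i)$.

\begin{lemma}\label{lem:root}
Let $U\neq 0$ be a $\Pi$-module of dimension $\beta$ with $N_\nu(\beta)=0$. Suppose $N_\nu\geq0$ on submodules of $U$, with equality only in dimensions proportional to $\beta$. Then $\beta$ is a multiple of a root.
\end{lemma}
\begin{proof}
We use induction on $\dim U$ and may assume that $\beta$ is not a multiple of a simple root. Its support is connected, since otherwise $N_\nu$ would vanish on the corresponding summands. If $(\beta,e_i)\le0$ for all $i$, then $\beta$ is a root.

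So suppose $(\beta,e_i)>0$, and write $\varepsilon=\varepsilon_i(U)$ and $\varepsilon'=\varepsilon_i'(U)$. The hypothesis gives $\nu_i>\varepsilon$ if $\varepsilon>0$, and $(\beta,e_i)-\nu_i>\varepsilon'$ if $\varepsilon'>0$. As $\varepsilon+\varepsilon'\ge(\beta,e_i)$, exactly one of $\varepsilon,\varepsilon'$ is nonzero. Passing to the dual module and to $(\beta,-)-\nu$ if necessary, we may assume $\varepsilon'=0$ and $\nu_i>\varepsilon$.

Let $\widetilde U$ be the sum of the spaces adjacent to $i$, with structure maps $a:\widetilde U\twoheadrightarrow U_i$ and $b:U_i\to\widetilde U$. Replacing $U_i$ by $\ker a$ gives the reflected module $U'$, of dimension $s_i\beta$ and with the same endomorphism $ba$ of $\widetilde U$. A collection $A$ of subspaces at the vertices $j\ne i$ extends to a submodule of $U$ if and only if it extends to one of $U'$.

Given such an $A$, put $n=\dim\widetilde A$ and $u=\dim a(\widetilde A)$. The smallest extension to $U$ has dimension $u$ at $i$. An extension to $U'$ has dimension between $u-\varepsilon$ and $n-u$ at $i$. After applying $s_i$, its $i$th coordinate $y$ therefore satisfies $u\le y\le n-u+\varepsilon$. Changing the $i$th coordinate from $u$ to $y$ increases $N_\nu$ by
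\[
(y-u)(\nu_i+n-y-u),
\]
which is positive unless $y=u$. Hence $U'$ satisfies the hypothesis for $N_\nu\circ s_i$, and induction applies.
\end{proof}

\begin{prop}\label{prop:subs}
Suppose all vectors are integral and \emph{(D)} holds. Then $N(U)\ge0$ for every submodule $U$ of a stable module $V$.
\end{prop}
\begin{proof}
Suppose not. Move $\theta$ to a general nearby real point of $\alpha^\perp$, keeping the signs of $\theta\cdot\beta$ for $0<\beta<\alpha$. Take the least $t>0$ for which $N_t=N+t\theta$ is nonnegative on submodules of $V$. Call a proper nonzero submodule \emph{tight} if $N_t$ vanishes on it.

Since $\theta$ is general, the dimension vectors of tight submodules are positively proportional modulo $\alpha$. Comparing coordinates at $\infty$ leaves two cases. Either they are all proportional and vanish at $\infty$, or this is true of the corresponding quotients. Choose a tight $U$, maximal in the first case and minimal in the second.

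Lemma \ref{lem:root} applies to $U$ with the function $N_t$, and to $V/U$ with the function $x\mapsto N_t(\udim U+x)$. One of the two dimension vectors has coordinate $1$ at $\infty$, so it is a root. The other is $k\beta$ for a root $\beta$. Thus $(\beta,k)$ is a wall, and
\[
0>N(U)=k\bigl(\sgn(\theta\cdot\beta)\,\lambda\cdot\beta-n(\beta,k)/2\bigr),
\]
contradicting (D).
\end{proof}

\section{Intersection Numbers on Nilpotent Varieties}\label{sec:int}
Here we attach a nonnegative integer to a component and give a criterion for it to be positive. Throughout this section $Q$ has no loops.

\subsection{Lagrangian Cycles}
Let $\U$ be the $\C$-vector space with basis the components $[Z]$. By \cite{Lu1,KS,He2}, taking characteristic cycles identifies the complexified Grothendieck group of Lusztig's sheaves with $\U$. Induction makes $\U$ an algebra, with the right-hand factor playing the role of the submodule. Up to a twist by signs, it is the enveloping algebra $U(\fn)$ of half the Kac--Moody algebra, with generators $f_i=[S_i]$. The twist does not change homogeneous left ideals, so we suppress it. Let $f_i^{(t)}=[S_i^{\oplus t}]$. We use two further facts from these references.
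\begin{enumerate}
\item[(C1)] The left ideal $\U f_i^t$ is spanned by the components with $\varepsilon_i\ge t$. If $\varepsilon_i(Z)=0$, then $[Z]f_i^{(t)}\equiv[Z^+]$ modulo $\U f_i^{t+1}$. Here a general point of $Z^+$ has $\varepsilon_i=t$, and its quotient by $S_i^{\oplus t}$ is general in $Z$. The same holds for $\varepsilon'_i$ and left multiplication.
\item[(C2)] Each point of a component occurring in an element of $\U\cdot\U_\gamma$ has a submodule of dimension $\gamma$.
\end{enumerate}

Let $\nu\in\Z^{Q_0}$, and write $\nu=\nu^+-\nu^-$ for its positive and negative parts. Let $Z\subseteq\Lambda_\beta$ be a component with $N_\nu(\beta)=0$. Let $\widetilde Z$ be the variety of modules $V\in Z$ with linear maps $V_i\to\C^{\nu_i^+}$ that are injective on the socle, up to isomorphism. Equivalently, $\widetilde Z$ parametrizes the submodules belonging to $Z$ of the injective hull $\mathbf I$ of $\bigoplus S_i^{\oplus\nu_i^+}$.

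This projective variety is nonempty exactly when $\varepsilon_i(Z)\le\nu_i^+$ for all $i$. It is then irreducible of dimension $\nu^+\cdot\beta-\frac12(\beta,\beta)=\nu^-\cdot\beta$. Define
\[
\sigma_\nu(Z)=\int_{\widetilde Z}\prod_i c_{\rm top}(V_i^*)^{\nu_i^-},
\]
and extend linearly to $\U_\beta$. The bundles $V_i^*$ are globally generated, so $\sigma_\nu(Z)\geq0$.

\begin{thm}\label{thm:pos}
Suppose $T\subseteq Q_0$ spans a Dynkin quiver and $\beta_j=1$ for $j\notin T$. If $N_\nu\ge0$ on all submodules of a general $V\in Z$, then $\sigma_\nu(Z)>0$.
\end{thm}

\subsection{A Coefficient Formula}
For a sequence $w=(b_1,\dots,b_d)$ of dimension vectors with partial sums $\beta_s=b_1+\dots+b_s$, put
\begin{equation}\label{eq:kappa}
\kappa(w)=\text{the coefficient of }\prod_{s<d}u_s^{N(\beta_s)}\text{ in }\prod_{s<t}(1-u_su_{s+1}\cdots u_{t-1})^{(b_s,b_t)}.
\end{equation}
In this section we take $N=N_\nu$.

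\begin{lemma}\label{lem:words}
We have $\sigma_\nu(f_{i_d}\cdots f_{i_1})=\kappa(e_{i_1},\dots,e_{i_d})$.
\end{lemma}
\begin{proof}
Consider representations of the double quiver together with an invariant flag $0=U_0\subset\dots\subset U_d$ such that $U_s/U_{s-1}\cong S_{i_s}$. On this smooth variety, $\mu$ is a section of the bundle of graded endomorphisms lowering the flag. By the formula for characteristic cycles of proper direct images \cite[\S9]{Gi}, the cycle $f_{i_d}\cdots f_{i_1}$ is the pushforward of the localized top Chern class of that section.

Adding the maps to the $\C^{\nu_i^+}$ and dividing by base change gives a tower of projective bundles. With $i=i_s$, its $s$th step chooses a line in
\[
\Bigl(\C^{\nu_i^+}\oplus\bigoplus_{j-i}(U_{s-1})_j\Bigr)\Big/(U_{s-1})_i,
\]
where the sum is over edges at $i$. Let $h_s=c_1((U_s/U_{s-1})^*)$. The top Chern class is the product of the $h_t-h_s$ over $s<t$ with $i_s=i_t$.

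By the projective bundle formula, our integral is the coefficient of $\prod h_s^{-1}$ in
\[
\prod_sh_s^{-\nu_{i_s}}\prod_{s<t}(h_t-h_s)^{(e_{i_s},e_{i_t})},
\]
expanded in the variables $u_s=h_s/h_{s+1}$. Since $1-\nu_{i_s}+(e_{i_s},\beta_{s-1})=N(\beta_{s-1})-N(\beta_s)$, this is \eqref{eq:kappa}.
\end{proof}

\begin{lemma}\label{lem:reflect}
If $\nu_i=-t<0$, then $N_{s_i\nu}(\gamma+te_i)=N_\nu(\gamma)$ for all $\gamma$, and $\sigma_{s_i\nu}(af_i^{(t)})=\sigma_\nu(a)$ for all $a\in\U_\beta$.
\end{lemma}
\begin{proof}
The first identity is a direct computation. For the second we may take $a$ to be a monomial. In \eqref{eq:kappa} for $af_i^t$, the required exponent of $u_t$ is zero. Setting $u_t=0$ gives $\sigma_{s_i\nu}(af_i^t)=\sigma_{s_i\nu}(f_i^t)\sigma_\nu(a)$. Finally $\sigma_{s_i\nu}(f_i^{(t)})=1$, because the relevant variety is a point.
\end{proof}

\subsection{The Dominant Case}
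\begin{lemma}\label{lem:thin}
Suppose $\beta_j=1$ for $j\notin T$, and $\varepsilon_i(Z)\le\nu_i$ for $i\in T$. Suppose also that $N_\nu(V\langle J\rangle)\ge0$ for general $V\in Z$ and all $J\subseteq Q_0\smallsetminus T$. Then $\sigma_\nu(Z)>0$.
\end{lemma}
\begin{proof}
If $S_j\subseteq V$ with $j\notin T$, then taking $J=\{j\}$ gives $\nu_j\geq1$. So $\widetilde Z$ is nonempty. The lines $V_j\subseteq\mathbf I$ for $j\notin T$ map $\widetilde Z$ to a product of projective spaces. Since $\nu^-$ vanishes on $T$, the number $\sigma_\nu(Z)$ is a multidegree of this map. By \cite[Theorem~A]{CCLMZ}, it is positive if for each $J$ the image in the factors indexed by $J$ has dimension at least $\sum_{j\in J}\nu_j^-$.

That image parametrizes the submodules $V\langle J\rangle\subseteq\mathbf I$. Let $\gamma$ be their general dimension vector. By Lemma \ref{lem:general} they are general in a component, and their maps to the $\C^{\nu_i^+}$ are general too. So the image has dimension
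\[
\nu^+\cdot\gamma-\tfrac12(\gamma,\gamma)=N_\nu(\gamma)+\nu^-\cdot\gamma\ \ge\ \sum_{j\in J}\nu_j^-.\qedhere
\]
\end{proof}

\subsection{Demazure Modules}
Let $\fg_T$ be the semisimple Lie algebra of the Dynkin quiver on $T$, and let $\fn_T$ be generated by the $f_i$ with $i\in T$. Let $W$ be a finite-dimensional simple $\fg_T$-module, $v\in W$ an extremal vector of weight $\nu|_T$, and $W'=U(\fn_T)v$ the associated Demazure module. The annihilator of $v$ in $U(\fn_T)$ is generated by the powers
\begin{equation}\label{eq:ann}
f_\gamma^{\,\max(0,\nu\cdot\gamma)+1}
\end{equation}
of the root vectors \cite{Jo,Po}.

\begin{lemma}\label{lem:demazure}
Let $E$ be a finite-dimensional $\fg_T$-module. Fix a constant, and call a weight \emph{long} if its squared length exceeds it. Let $K\subseteq E\otimes W$ be the sum of the simple submodules having a long weight. Then $K\cap(E\otimes W')$ is generated over $U(\fn_T)$ by vectors of long weight.
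\end{lemma}
\begin{proof}
Let $W_0\subseteq W$ be the lowest weight line. By the theorem of Polo and Mathieu \cite{Po,Mat}, $E\otimes W_0$ has a filtration whose quotients are Demazure modules. Joseph's Demazure functors \cite{Jo} commute with $E\otimes-$, take Demazure modules to Demazure modules, and have no higher derived functors on them.

Apply the functor taking $W_0$ to $W'$, and then the one for the longest Weyl group element. We obtain filtrations $F'_k$ of $E\otimes W'$ and $F_k$ of $E\otimes W$ such that $F_k/F_{k-1}$ is a simple $\fg_T$-module and $F'_k/F'_{k-1}$ is a Demazure submodule of it.

Suppose $y\in K\cap F'_k$ does not lie in $F'_{k-1}$. Then $F_k/F_{k-1}$ is a constituent of $K$, so its extremal weights are long. Lift the extremal generator of $F'_k/F'_{k-1}$ to a weight vector $z\in F_k'$. Its weight is long, so $z\in K$. Subtracting an element of $U(\fn_T)z$ moves $y$ into $K\cap F'_{k-1}$, and we conclude by induction on $k$.
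\end{proof}

\subsection{Proof of Theorem \ref{thm:pos}}
\subsubsection{Step 1: Passing to a dominant weight.}
Repeatedly reflect $\nu$ at a vertex of $T$ where it is negative. As $T$ is Dynkin, this ends at some $\nu^\sharp$ that is nonnegative on $T$. Let $i_1,\dots,i_l$ be the vertices used and $-t_1,\dots,-t_l$ the negative values. Put
\[
\mathcal M=\U\Big/\sum_{i\in T}\U f_i^{\nu^\sharp_i+1},\qquad v=f_{i_1}^{(t_1)}\cdots f_{i_l}^{(t_l)}v^\sharp,
\]
where $v^\sharp$ is the class of $1$. By (C1), $\mathcal M$ has as a basis the components with $\varepsilon_i\le\nu_i^\sharp$ for all $i\in T$.

For $J\subseteq Q_0\smallsetminus T$, say that a dimension vector has \emph{type $J$} if off $T$ it is the indicator function of $J$. Let $W=U(\fn_T)v^\sharp$, a simple $\fg_T$-module with extremal vector $v$. By the PBW theorem, the type $J$ parts of $\mathcal M$ and $\U v$ are $E_J\otimes W$ and $E_J\otimes W'$. Here $E_J$ is the type $J$ part of $U(\ker(\fn\to\fn_T))$, a finite-dimensional $\fg_T$-module. In type $J$, the function $N_{\nu^\sharp}$ is a constant minus half the squared length of the $\fg_T$-weight.

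Let $\mathcal J\subseteq\U$ be the left ideal generated by all $\U_\gamma$ with $N_\nu(\gamma)<0$. By \eqref{eq:ann}, $\mathcal J$ contains the annihilator of $v$. By (C2) and the hypothesis, $[Z]\notin\mathcal J$. Hence $[Z]v\ne0$.

Since $f_{i_1}v=0$, (C1) forces $\varepsilon_{i_1}(Z)=0$. Applying (C1) in this way $l$ times gives $[Z]v=[Z^\sharp]v^\sharp$. Here a general $V^\sharp\in Z^\sharp$ is obtained from a general $V\in Z$ by successively adding socles $S_{i_k}^{\oplus t_k}$. In particular $\varepsilon_i(Z^\sharp)\le\nu_i^\sharp$ for $i\in T$.

The components discarded at each step have empty $\widetilde Z$. So Lemma \ref{lem:reflect} gives $\sigma_\nu(Z)=\sigma_{\nu^\sharp}(Z^\sharp)$. By Lemma \ref{lem:thin}, it remains to show that $N_{\nu^\sharp}(V^\sharp\langle J\rangle)\geq0$ for all $J$. Enlarging $J$, we may assume that $V^\sharp\langle J\rangle$ has type $J$.

\subsubsection{Step 2: Components violating the inequality.}
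Let $\mathcal M^-$ be the $\fn_T$-submodule of $\mathcal M$ generated by the degrees of type $J$ with $N_{\nu^\sharp}<0$. Call a basis component $Y$ of type $J$ \emph{bad} if its points have a submodule of such a degree. By (C2), elements of $\mathcal M^-$ involve only bad components. We claim that $[Y]v^\sharp\in\mathcal M^-$ for every bad $Y$.

Let $U$ be a submodule of a general $B\in Y$, let $i\in T$, and let $k=\varepsilon_i'(U)$. Removing the top $S_i^{\oplus k}$ from $U$ changes $N_{\nu^\sharp}$ by
\[
k\bigl((\udim U,e_i)-\nu_i^\sharp-k\bigr)\le k\bigl(\varepsilon_i(U)-\nu_i^\sharp\bigr)\le0.
\]
So $Y$ is bad exactly when $N_{\nu^\sharp}(B\langle J\rangle)<0$.

If $B=B\langle J\rangle$, the claim is clear. Otherwise $k=\varepsilon_i'(Y)>0$ for some $i\in T$. Removing this top gives a smaller bad component $Y'$, and by induction $f_i^{(k)}[Y']v^\sharp\in\mathcal M^-$. By (C1), this element is $[Y]v^\sharp$ plus bad components with larger $\varepsilon'_i$. Descending induction on $\varepsilon'_i$ proves the claim.

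\subsubsection{Step 3: Conclusion.}
Let $B\subseteq V$ be the largest submodule vanishing off $T\cup J$. By Lemma \ref{lem:general} it is general in a component $Y$. Its submodules are submodules of $V$, so $[Y]\notin\mathcal J$. As in Step 1, $[Y]v=[Y^\sharp]v^\sharp$. Applying Lemma \ref{lem:general} at each of the $l$ steps shows that the preimage of $B$ in $V^\sharp$ is general in $Y^\sharp$. This preimage contains $V^\sharp\langle J\rangle$.

Suppose $N_{\nu^\sharp}(V^\sharp\langle J\rangle)<0$. Then $Y^\sharp$ is bad, so $[Y]v\in\mathcal M^-$. Apply Lemma \ref{lem:demazure} to $E_J$, with ``long'' meaning $N_{\nu^\sharp}<0$. We have $\mathcal M^-\subseteq K$, and by Lemma \ref{lem:reflect} the vectors of long weight in $E_J\otimes W'$ lie in $\mathcal Jv$. Hence $[Y]v\in\mathcal Jv$, and so $[Y]\in\mathcal J$. This contradiction proves the theorem.\hfill$\square$

\section{Admissible $\D$-Modules and Kirwan--Ness Strata}\label{sec:adm}
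We now match the simple equivariant $\D$-modules of finite multiplicity with Lusztig's sheaves for an auxiliary quiver.

\subsection{Admissible Modules}
In this section $Q$ has loops only at thick vertices. We write $R_\beta$ for the space of representations of dimension $\beta$ in which every loop is \emph{traceless}, and $G_\beta=\prod\GL(\beta_i)$. Let $c=\lambda-\frac12\operatorname{tr}_R\in\C^{Q_0}$. In terms of the Euler form of $Q$,
\begin{equation}\label{eq:c}
N(\beta)=c\cdot\beta+\langle\beta,\alpha-\beta\rangle.
\end{equation}
So $\beta$ is integral exactly when $c\cdot\beta\in\Z$.

A finitely generated $\D(R_\beta)$-module $M$ is \emph{twisted} if $x\mapsto x_R+c(x)$ integrates to $G_\beta$. Ext groups are taken in the twisted equivariant derived category. If a twisted complex has a nonzero fibre at a point, then $c$ integrates on the stabilizer. In that case every indecomposable summand of the point has integral dimension vector.

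A twisted module is \emph{admissible} if its $G_\beta$-multiplicities are finite. Its singular support $SS(M)$ then consists of nilpotent $\Pi$-modules. These form an isotropic subvariety (the argument of \cite[\S12]{Lu1} allows loops), so $M$ is holonomic.

Let $\eta\in\Z^{Q_0}$ with $\eta\cdot\beta=0$. We call $M$ \emph{$\eta$-semistable} if $SS(M)$ contains an $\eta$-semistable point, and \emph{$\eta$-unstable} otherwise. Passing to $\operatorname{gr}M$ shows that $M$ is semistable exactly when, for some irreducible $F$, the representation $F\otimes\eta^{-n}$ occurs in $M$ for infinitely many $n>0$. All these notions are therefore preserved by the Fourier transforms that reverse arrows.

\subsection{Induction and Restriction}
Let $\tau=(b_1,\dots,b_d)$ be a decomposition of $\beta$. Choose a cocharacter $\xi$ with decreasing weights on the blocks. It defines a parabolic $P$, a Levi $L$, and subspaces $R^{0},R^{>0},R^{<0}$ of $R_\beta$. Put $r=\dim G_\beta/P$.

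Let $\Ind$ be Lusztig's induction along $R^0/L\leftarrow R^{\ge0}/P\to R_\beta/G_\beta$, in its self-dual normalization, and let $\Res$ be its right adjoint. We use the following standard properties.
\begin{enumerate}
\item[(I1)] Points of $SS(\Ind H)$ have an invariant flag of type $\tau$. If $H$ is simple holonomic, then $\Ind H$ is a sum of shifts of simple modules, with multiplicities symmetric about degree $0$ \cite{Mo}.
\item[(I2)] Put $\Delta=H\boxtimes\cO_{R^{>0}}\boxtimes\delta_0$, where $\delta_0$ is the delta module on $R^{<0}$. Then
\[
\Hom_{G_\beta}(F,H^j\Ind H)=H^{j+r}(\fg_\beta,L;\Delta\otimes F^*).
\]
This is the description of averaging as a derived Zuckerman functor \cite{MP}.
\item[(I3)] Up to a shift and a character, $\Res M$ is the Koszul complex $C^\bullet(\mathfrak a,M)$. Here $\mathfrak a\subset\D(R_\beta)$ is the space of linear functions on $T^*R_\beta$ vanishing on $(T^*R_\beta)^{\ge0}$.
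\item[(I4)] The complex $\Res_\tau\Ind_{\tau'}H$ has a finite filtration indexed by the relative positions of two flags of types $\tau,\tau'$. Up to shift, each piece is obtained by restricting $H$ to the common refinement and inducing to $L$. For a position that permutes the blocks, the piece is the permuted $H$ shifted by $[\sum(b_s,b_t)]$, summed over the inverted pairs.
\end{enumerate}
Property (I4) is the Mackey formula of \cite[\S9.2]{Lu2} and \cite{FLX}. Its proof uses only base change and homotopy invariance, so it applies to twisted holonomic complexes.

The functor $\Res$ preserves admissibility. Indeed, let $\mathfrak u$ be the nilradical of $\operatorname{Lie}P$. By Kostant's theorem, $H^\bullet(\mathfrak u,C^\bullet(\mathfrak a,M))$ has finite $L$-multiplicities. It is the limit of a spectral sequence with terms $H^p(\mathfrak u)\otimes H^q(\mathfrak a,M)$, and induction on $q$ gives the claim.

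\begin{prop}\label{prop:KN}
Let $M$ be simple, admissible and $\eta$-unstable. Then $M$ is, up to shift, a summand of $\Ind(H_1\boxtimes\dots\boxtimes H_d)$ for some simple admissible modules $H_s$ and some type $\tau$ with $\eta\cdot b_1<0$. No vertex carrying a loop lies in the support of two blocks.
\end{prop}
\begin{proof}
Consider the Kirwan--Ness stratification of $T^*R_\beta$ by Harder--Narasimhan type \cite{Ki}. Order it totally so that closures meet only higher strata. Let $S$, of type $\tau$, be the lowest stratum meeting $SS(M)$. Write $Y=(T^*R_\beta)^{\ge0}$. Let $O\subseteq T^*R^0$ be the locus where each block is semistable, and $Y^{ss}\subseteq Y$ its preimage. Then $S=G_\beta\times_PY^{ss}$. Call a complex on $R^0$ \emph{negligible} if its singular support misses $O$.

\emph{Step 1.} Let $M'$ be a twisted holonomic module whose singular support lies in $S$ and higher strata. We claim that $H^j(\mathfrak a,M')$ is negligible for $j<r$, and for all $j$ if $SS(M')$ misses $S$. We also claim that $H^r(\mathfrak a,M')$ is not negligible if $SS(M')$ meets $S$.

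An invariant good filtration gives a spectral sequence starting from $\Ext^\bullet(\cO_Y,\operatorname{gr}M')$. In each $\xi$-weight its terms are finitely generated over $\C[T^*R^0]$, so it stabilizes. Away from the higher strata, $\operatorname{gr}M'$ is a finite extension of equivariant sheaves $\mathcal G$ on $S$. These are flat over $G_\beta/P$. Over $Y^{ss}$, each $\mathcal G$ therefore contributes
\[
\mathcal G|_{Y^{ss}}\otimes\det(\fg_\beta/\operatorname{Lie}P)\otimes\textstyle\bigwedge^j\mathcal N_S
\]
in degree $r+j$, where $\mathcal N_S$ is the normal bundle. Functions on $Y$ have nonpositive $\xi$-weights, and $\mathcal N_S$ has negative weights. So if some $\mathcal G$ is nonzero, there is a highest weight over $O$, and it occurs only in degree $r$. It cannot cancel in the spectral sequence. This proves the claims.

Now let $F$ be a bounded complex with such cohomology modules. Looking at the lowest one whose singular support meets $S$, we see that if $\Res F$ is negligible, then $SS(F)$ misses $S$.

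\emph{Step 2.} A point of $O$ has only one invariant flag of type $\tau$, namely its Harder--Narasimhan flag. By (I1) and (I4), all pieces of $\Res\Ind H$ other than $H$ itself are thus negligible.

Apply $\Res$ to the counit $\Ind\Res M\to M$. The result is a split surjection between complexes with equally many non-negligible composition factors, so its cone is negligible. By Step 1, the cone of the counit has singular support missing $S$. Hence $M$ is a composition factor of the cohomology of $\Ind H$ for some composition factor $H$ of $\Res M$. By (I1) it is a summand.

If a loop vertex were shared by two blocks, then $R^0$ would contain a trivial representation of $L$. A Weyl algebra would then act on the finite-dimensional multiplicity spaces of $H$, which is impossible. So $R^0=\prod R_{b_s}$. Since $H$ is simple with finite multiplicities, it is an exterior product.
\end{proof}

\subsection{Letters}
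Let $i$ be a vertex without loops, and make it a source by Fourier transform. The open substack of $R_\beta/G_\beta$ where the outgoing map at $i$ is injective is a Grassmann bundle. Taking cokernels identifies it with the open substack, in dimension $s_i\beta$ and with $i$ a sink, where the incoming map is surjective. The twist changes from $c$ to $s_ic$. We use this \emph{reflection} in two ways.
\begin{enumerate}
\item[(R1)] If $e_i$ is not integral, no nonzero twisted complex is supported off these open sets. So the two twisted derived categories are equivalent, and every object is the $*$-extension of its restriction.
\item[(R2)] If $\eta_i<0$, the semistable loci lie over these open sets, and they correspond for $\eta$ and $s_i\eta$ \cite{Maf}. So the simple semistable twisted modules correspond. For $\eta_i>0$, exchange source and sink.
\end{enumerate}

A \emph{letter} is an integral real root $b\le\alpha$ that is not a sum of two or more integral roots.

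\begin{lemma}\label{lem:letters}
Let $b$ be a letter.
\begin{enumerate}
\item The twisted derived category of $R_{kb}$ is equivalent to that of $\mathrm{pt}/\GL_k$. Write $C_b^{(k)}$ for its simple module, and $C_b=C_b^{(1)}$.
\item For a proper decomposition of $b$, the twisted category of $R^0$ is zero.
\item Every irreducible representation $F$ of $G_b$ on which the scalars act as they do on $C_b$ occurs in $C_b$ with multiplicity $\dim F$.
\item We have $(b,b')\le0$ for every other letter $b'$.
\end{enumerate}
Let $Q^\lambda$ be the loop-free quiver whose vertices are the letters, with $-(b,b')$ edges between $b$ and $b'$. Every integral real root $\beta\le\alpha$ is the image of a real root of $Q^\lambda$.
\end{lemma}
\begin{proof}
Suppose $b\neq e_i$ and $(b,e_i)>0$. Then $e_i$ is not integral, since $b=s_ib+(b,e_i)e_i$. Hence $s_i$ matches the integral roots for $c$ with those for $s_ic$. So a sequence of nonintegral reflections takes $b$ to a simple root, and (R1) gives (1).

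It also follows that $s_b$ permutes the integral roots other than $b$. This gives (4), since otherwise $b'=s_bb'+(b,b')b$ would decompose. For (2), a nonzero fibre would express $b$ as a sum of at least two integral roots, by Kac's theorem.

Assertion (3) is clear for a simple root. By (R1), multiplicities on either side of a nonintegral reflection are Euler characteristics on the common open substack. There, Schur complexes give each representation of one group a finite resolution by representations of the other. Both rank and Euler characteristic are additive, so (3) propagates.

Finally, lower the height of $\beta$ by simple reflections for as long as they are nonintegral. This produces a letter $b\le\beta$ with $(\beta,b)>0$. Either $\beta=b$, or $s_b\beta$ is a smaller integral real root and we use induction.
\end{proof}

\subsection{Comparison with Lusztig's Sheaves}
For a word $w=(b_1,\dots,b_d)$ in the letters, let $I_w=\Ind(C_{b_1}\boxtimes\dots\boxtimes C_{b_d})$. It is admissible by (I2) and Lemma \ref{lem:letters}(3). Let $I'_w$ be Lusztig's complex for the same word in the vertices of $Q^\lambda$.

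\begin{prop}\label{prop:match}
There is an injective map $\cL\mapsto M(\cL)$ from Lusztig's simple sheaves for $Q^\lambda$ to simple admissible modules. For every $w$, it takes the decomposition of $I'_w$ to that of $I_w$, including shifts.
\end{prop}
\begin{proof}
Let $K$ be the free $\Z[v^{\pm1}]$-module on the simple admissible modules, with the bilinear form
\[
\{M,M'\}=\sum_j\dim\Ext^j(M,M')v^j\ \in\ \delta_{M,M'}+v\Z[[v]].
\]
Lowest-order terms show that $\{a,a\}\neq0$ for $a\neq0$. Define $K'$ in the same way from Lusztig's sheaves.

By Lemma \ref{lem:letters}(2), only permutations contribute to (I4) for two words. All their shifts have the same parity, so the resulting long exact sequences of Ext groups split. Hence
\[
\{I_w,I_{w'}\}=(1-v^2)^{-d}\sum_{\pi:\,\pi w'=w}v^{-\sum(b_s,b_t)},
\]
where the inner sum runs over the pairs inverted by $\pi$. The same formula holds for the $I'_w$. So $[I'_w]\mapsto[I_w]$ defines an isometry over $\mathbb Q(v)$. By (I1) it commutes with $v\mapsto v^{-1}$.

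By Lemma \ref{lem:letters}(1), $[I_{(b,\dots,b)}]$ is a multiple of $[C_b^{(k)}]$, and comparing norms shows that the factor is the quantum factorial $[k]!$. Divided-power monomials span $K'$ over $\Z[v^{\pm1}]$ \cite[Theorem~13.2.11]{Lu2}. Thus $K'$ maps into $K$.

The image of $[\cL]$ has symmetric Laurent coefficients and norm in $1+v\Z[[v]]$. It is therefore $\pm[M]$ for a simple $M$, and distinct $\cL$ give distinct $M$. The sign is $+$, because $\cL$ occurs in some $I'_w$ and multiplicities are nonnegative.
\end{proof}

Call a word \emph{$\eta$-destabilizing} if $\eta$ is negative on one of its partial sums. By (I1), all summands of $I_w$ and $I'_w$ are then unstable.

\begin{thm}\label{thm:class}
Assume \emph{(F)}. Let $0<\beta\le\alpha$, with $\beta_i\in\{0,\alpha_i\}$ at each loop vertex. Every simple admissible module on $R_\beta$ is of the form $M(\cL)$. If it is $\eta$-unstable, it occurs in $I_w$ for some $\eta$-destabilizing $w$. In particular, there are finitely many such modules.
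\end{thm}
\begin{proof}
We use induction on $\beta$. For unstable modules, both assertions follow from Proposition \ref{prop:KN} and the inductive hypothesis.

Choose $\eta\in\beta^\perp$ nonzero on every $0<\gamma<\beta$ not proportional to $\beta$. It remains to treat a simple $M$ that is semistable for both $\eta$ and $-\eta$. A stable factor of a semistable $\Pi$-module has dimension $\gamma$ proportional to $\beta$. Lemma \ref{lem:root} applies to it with the function $x\mapsto t\eta\cdot x+\frac12(x,\gamma-x)$ for $t\gg0$. Hence $\beta=k\beta_0$ for an indivisible root $\beta_0$.

\emph{Step 1: $\beta_0$ is real.} Suppose not. Then $\beta$ is an integral imaginary root. By (F) its support has a thin vertex, so $k=1$ and semistable points are stable.

Choose homogeneous semi-invariants of weights $\eta^{n}$ and $\eta^{-n}$, neither vanishing identically on $SS(M)$. Lift them to semi-invariant differential operators. Each acts injectively on $M$: if it killed $m\neq0$, its symbol would vanish on $SS(\D m)=SS(M)$. So for each $F$ the multiplicity of $F\otimes\eta^{jn}$ in $M$ is independent of $j$.

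Let $Z$ be an irreducible component of $SS(M)$ meeting the $\eta$-stable locus. The module $\operatorname{gr}M$ contains a nonzero equivariant torsion-free $\C[Z]$-module. Hence the spaces of semi-invariants of weight $\eta^{-jn}$ in $\C[Z]$ have bounded dimension, and the stable part of $Z$ is a single orbit. Thus $\dim R_\beta=\dim G_\beta-1$. This says that $p(\beta)=\ell$, the number of loops in the support of $\beta$.

Reflect $\beta$ into the fundamental region. This does not change its coordinates at loop vertices. There $p(\beta)=1-\frac12\sum_j\beta_j(\beta,e_j)$, and every $j$ contributes a nonnegative amount. A vertex of the support with $g\geq1$ loops has $\beta_j\geq2$. It also has a neighbour in the support, since $\beta$ is indivisible. It therefore contributes at least $(g-1)\beta_j^2+\beta_j/2\ge g$. So $p(\beta)\ge1+\ell$, a contradiction.

\emph{Step 2: identifying $M$.} By (R2) we can reflect $\beta_0$ to a simple root. This shows that $\beta_0$ is integral and that $M$ is the only simple $\eta$-semistable twisted module on $R_\beta$.

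By Lemma \ref{lem:letters}, $\beta_0$ is the image of a real root $x$ of $Q^\lambda$. For generic stability the quiver variety of dimension $x$ is a point. So there is an $\eta$-semistable nilpotent module of dimension $x$, and hence one of dimension $kx$. It lies in $SS(\cL)$ for some $\cL$, because characteristic cycles span $\U$.

This $\cL$ occurs in no destabilizing $I'_w$, so $M(\cL)$ occurs in no destabilizing $I_w$. By the first paragraph of the proof, $M(\cL)$ is semistable. Hence $M=M(\cL)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\subsection{Outline}
For a twisted module $M$ on $R_\alpha$, let $M^\lambda=\Hom(\cQ_\lambda,M)$ be its space of $G$-invariants. The main point is the following statement, made in the setting of Section \ref{sec:adm}.

\begin{prop}\label{prop:key}
Assume \emph{(F)} and \emph{(D)}. If $M$ is a simple, admissible, $\theta$-semistable module on $R_\alpha$, then $M^\lambda\neq0$.
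\end{prop}

We prove this by computing $\dim M^\lambda$ in terms of the numbers $\sigma_\nu$. Applied to all slices, it shows that $\A_\lambda^\theta$ generates its category of modules. Exactness of global sections then follows formally.

\subsection{Proof of Proposition \ref{prop:key}}
We first show that for every word $w$ of total dimension $\alpha$,
\begin{equation}\label{eq:euler}
\sum_j(-1)^j\dim H^j(I_w)^\lambda=\kappa(w).
\end{equation}
By (I2), the left side is $(-1)^r$ times the Euler characteristic of the finite-dimensional complex $\Hom_L(\bigwedge^\bullet(\fg/\operatorname{Lie}L),\Delta)$. As a representation of $L$,
\[
\Delta=\bigotimes_sC_{b_s}\otimes\operatorname{Sym}\bigl((R^{>0})^*\oplus R^{<0}\bigr)\otimes\det R^{<0}.
\]
By Lemma \ref{lem:letters}(3), we need only track the characters of the block scalars. Let $u_s$ record weight $-1$ for the scalars on the first $s$ blocks, and put $y_{st}=u_s\cdots u_{t-1}$. The contributions are as follows.
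\begin{itemize}
\item The modules $C_{b_s}$ give $\prod u_s^{-c\cdot\beta_s}$.
\item The symmetric algebra gives one factor $(1-y_{st})^{-1}$ for each matrix entry between blocks $s<t$.
\item The determinant gives $\prod u_s^{a_s}$, where $a_s$ counts the matrix entries from the first $s$ blocks to the remaining ones.
\item The exterior algebra, together with the sign $(-1)^r$, gives $\prod_{s<t}\bigl(y_{st}^{-1}(1-y_{st})^2\bigr)^{b_s\cdot b_t}$.
\end{itemize}
By \eqref{eq:c}, the product is $\prod u_s^{-N(\beta_s)}\prod_{s<t}(1-y_{st})^{(b_s,b_t)}$. Its constant term is $\kappa(w)$, which proves \eqref{eq:euler}.

By Theorem \ref{thm:class}, $M=M(\cL)$ for a sheaf $\cL$ of some dimension $\alpha'$. Let $Q'$ be the full subquiver of $Q^\lambda$ on the support of $\alpha'$. By Lemma \ref{lem:change}, the data $(Q',\alpha',\lambda',\theta')$ satisfy (F) and (D). All vectors for $Q'$ are integral, so (F) says that its nonabelian part is Dynkin. Write its function $N$ as $N_\nu$.

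The words span $\U_{\alpha'}$. So \eqref{eq:euler}, Lemma \ref{lem:words} and Proposition \ref{prop:match} give
\begin{equation}\label{eq:dim}
\dim M^\lambda=\sum_Z m_Z\,\sigma_\nu(Z),
\end{equation}
where $\sum m_Z[Z]$ is the characteristic cycle of $\cL$. Every term is nonnegative.

The sheaf $\cL$ is $\theta'$-semistable. Otherwise Theorem \ref{thm:class}, applied to $Q'$, would place it in a destabilizing $I'_w$, and $M$ would be unstable. So some $Z$ with $m_Z>0$ has a stable general point. By Proposition \ref{prop:subs} and Theorem \ref{thm:pos}, $\sigma_\nu(Z)>0$.\hfill$\square$

\subsection{Restriction to Slices}
We return to an arbitrary $Q$ and prove part (1). Put $\lambda_n=\lambda+n\theta$ and $B=\operatorname{End}(\cQ_{\lambda_n})^{\rm op}$. Let $J\subseteq B$ be the ideal spanned by the endomorphisms that factor through $\cQ_\lambda$. We claim that $J=B$ for $n\gg0$.

A semisimple $\Pi$-module $x$ of dimension $\alpha$ gives a decomposition $\alpha=\sum\alpha_s'b_s$ as in Lemma \ref{lem:change}, by \eqref{eq:CB} and \cite[Theorem~1.2]{CB2}. Only finitely many decompositions occur. The slice at $x$ is given by the quiver $Q'$ with traceless loops, so loops at thin vertices disappear.

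Bezrukavnikov and Losev \cite[\S\S3.3--3.4]{BL} construct an exact restriction functor on Harish-Chandra bimodules at $x$. It is compatible with tensor products and takes the bimodules $\Hom(\cQ_\lambda,\cQ_{\lambda_n})$, $\Hom(\cQ_{\lambda_n},\cQ_\lambda)$ and $B$ to their counterparts for the slice. It thus takes $B/J$ to the analogous quotient $B'/J'$. If $x$ is general in a component of the associated variety of a bimodule, the restriction is nonzero and finite-dimensional.

Each slice satisfies (F) and (D), and has finitely many simple admissible modules by Theorem \ref{thm:class}. Take $n$ so large that, for every slice, each unstable one has $M^{\lambda'_n}=0$.

If $J\ne B$, then for some slice $B'/J'$ has a finite-dimensional simple module $H$. The module $\cQ_{\lambda'_n}\otimes_{B'}H$ is admissible, because each multiplicity space of $\cQ_{\lambda_n'}$ is finitely generated over $B'$. It has a simple quotient $M$ with $M^{\lambda_n'}=H$. By the choice of $n$, $M$ is semistable. Proposition \ref{prop:key} then gives $M^{\lambda'}\neq0$. As $M$ is simple, it is generated by each of these two spaces, so $H=J'H=0$. This contradiction proves the claim.

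Thus $\cQ_{\lambda_n}$ is a direct summand of a finite sum of copies of $\cQ_\lambda$. Restrict to $X$, where $\cQ_\lambda$ becomes $\A=\A^\theta_\lambda$ and $\cQ_{\lambda_n}$ becomes a module $\mathcal P$. For $n\gg0$ localization holds at $\lambda_n$ \cite[Corollary~5.17]{BPW}. So $\mathcal P$ is a projective generator of the category of coherent $\A$-modules, and this category has finite homological dimension.

Suppose $\A$ had projective dimension $e>0$. Then $\Ext^e(\A,\mathcal P)\neq0$. But $\mathcal P$ is a summand of a sum of copies of $\A$, and $\Ext^e(\A,\A)=H^e(X,\A)=0$. Hence $\A$ is a projective generator, which proves part (1).

\subsection{The Converse and the Corollaries}
Let $(\beta,k)$ be a wall with $\beta$ integral, and let $n$ be its width. If $\beta$ is real, the width increases with $k$, so we may take $k$ maximal. The proviso gives $(\alpha,\beta)\le0$, so $n\geq 2k$. If $\beta$ is imaginary, then $k=1$ by (F), and $n\ge2$ by the proviso. In both cases $0<k<n$.

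Take a general deformation parameter orthogonal to $\beta$ and $\alpha$. By \cite[Theorem~1.2]{CB2}, the deformed preprojective algebra has simple modules $V_1$ and $V_2$ of dimensions $\beta$ and $\alpha-k\beta$. The slice at $V_1^{\oplus k}\oplus V_2$ is resolved by $T^*\mathrm{Gr}(k,n)$. Its quantization is the sheaf of differential operators on $\cO(e)$, where $e=\sgn(\theta\cdot\beta)\lambda\cdot\beta-n/2\in\Z$.

Abelian localization for $\A_\lambda^\theta$ implies abelian localization for its slice quantizations \cite[\S\S1.4 and 2]{Lo1}. So $\cO(e)$ must have a nonzero section, and $e\geq0$. This proves part (2).

\begin{proof}[Proof of Corollary \ref{cor:dynkin}]
The conjecture is intrinsic to $X$ and compatible with products. Apply the reflection isomorphisms \cite{Maf} that lower $\alpha$; they keep $Q_T$ Dynkin. Either $X$ is a point, or we reach the fundamental region, where $\alpha$ is imaginary and so still has a thin vertex.

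Since $Q_T$ is Dynkin, \cite[Theorem~8.1]{CB2} shows that the proviso can then fail in only one way: $Q$ consists of two parts joined by one edge between thin vertices. In that case $X$ is a product. So we may assume the proviso.

Every quantization is some $\A^\theta_\lambda$, by Kirwan surjectivity \cite{MN3}. The slices above show that the singular hyperplanes of \cite{Lo1} are given by $\lambda\cdot\beta\in\{1-\frac n2,2-\frac n2,\dots,\frac n2-1\}$. The conjectured criterion is therefore (D).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gldim}]
Choose a generic $\theta$ such that $\theta\cdot\beta$ has the sign of $\operatorname{Re}\lambda\cdot\beta$ whenever $0<\beta<\alpha$ and the latter is nonzero. Then (D) holds. Abelian localization implies finite homological dimension.
\end{proof}

\section{The Star-Shaped Quiver}
We finish by deducing Theorem \ref{thm:polygon}. The nonabelian part is the central vertex $0$, so (F) holds. For $S\subseteq\{1,\dots,m\}$ write $e_S=\sum_{j\in S}e_j$. Up to replacing $\beta$ by $\alpha-\beta$, every $0<\beta<\alpha$ is $e_S$ or $e_0+e_S$. In these two cases $(\beta,\alpha-\beta)$ equals $-2|S|$ and $2-m$ respectively. So the proviso of Theorem \ref{thm:main}(2) holds.

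The walls are the decompositions $\alpha=e_j+(\alpha-e_j)$, of width $2$, and $\alpha=(e_0+e_S)+(e_0+e_{S^c})$, of width $m-2$. Since $\lambda\cdot\alpha=0$, we have $\lambda\cdot(e_0+e_S)=\lambda_S/2$, and similarly for $\theta$. Condition (D) thus becomes the two conditions of Theorem \ref{thm:polygon}.\hfill$\square$

\begin{thebibliography}{CCLMZ}
\bibitem[BKT]{BKT} P. Baumann, J. Kamnitzer and P. Tingley, \emph{Affine Mirkovi\'c--Vilonen polytopes}, Publ. Math. IH\'ES 120 (2014).
\bibitem[BB]{BB} A. Beilinson and J. Bernstein, \emph{Localisation de $\mathfrak g$-modules}, C. R. Acad. Sci. Paris 292 (1981).
\bibitem[BK]{BK} G. Bellamy and T. Kuwabara, \emph{On deformation quantizations of hypertoric varieties}, Pacific J. Math. 260 (2012).
\bibitem[BL]{BL} R. Bezrukavnikov and I. Losev, \emph{Etingof's conjecture for quantized quiver varieties}, Invent. Math. 223 (2021).
\bibitem[BPW]{BPW} T. Braden, N. Proudfoot and B. Webster, \emph{Quantizations of conical symplectic resolutions I}, Ast\'erisque 384 (2016).
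\bibitem[CCLMZ]{CCLMZ} F. Castillo, Y. Cid-Ruiz, B. Li, J. Monta\~no and N. Zhang, \emph{When are multidegrees positive?}, Adv. Math. 374 (2020).
\bibitem[CB1]{CB1} W. Crawley-Boevey, \emph{On the exceptional fibres of Kleinian singularities}, Amer. J. Math. 122 (2000).
\bibitem[CB2]{CB2} W. Crawley-Boevey, \emph{Geometry of the moment map for representations of quivers}, Compositio Math. 126 (2001).
\bibitem[DSW]{DSW} H. Derksen, A. Schofield and J. Weyman, \emph{On the number of subrepresentations of a general quiver representation}, J. London Math. Soc. 76 (2007).
\bibitem[FLX]{FLX} J. Fang, Y. Lan and J. Xiao, \emph{The parity of Lusztig's restriction functor and Green's formula}, J. Algebra 618 (2023).
\bibitem[Fe]{Fe} S. Fernando, \emph{Lie algebra modules with finite-dimensional weight spaces I}, Trans. Amer. Math. Soc. 322 (1990).
\bibitem[Gi]{Gi} V. Ginzburg, \emph{Characteristic varieties and vanishing cycles}, Invent. Math. 84 (1986).
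\bibitem[GS]{GS} I. Gordon and J. T. Stafford, \emph{Rational Cherednik algebras and Hilbert schemes}, Adv. Math. 198 (2005).
\bibitem[He1]{He1} L. Hennecart, \emph{Microlocal characterization of Lusztig sheaves for affine quivers and $g$-loops quivers}, Represent. Theory 26 (2022).
\bibitem[He2]{He2} L. Hennecart, \emph{Geometric realisations of the unipotent enveloping algebra of a quiver}, Adv. Math. 441 (2024).
\bibitem[Jo]{Jo} A. Joseph, \emph{On the Demazure character formula}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985).
\bibitem[Ka]{Ka} V. Kac, \emph{Root systems, representations of quivers and invariant theory}, Lecture Notes in Math. 996, Springer, 1983.
\bibitem[KR]{KR} M. Kashiwara and R. Rouquier, \emph{Microlocalization of rational Cherednik algebras}, Duke Math. J. 144 (2008).
\bibitem[KS]{KS} M. Kashiwara and Y. Saito, \emph{Geometric construction of crystal bases}, Duke Math. J. 89 (1997).
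\bibitem[Ki]{Ki} F. Kirwan, \emph{Cohomology of Quotients in Symplectic and Algebraic Geometry}, Princeton Univ. Press, 1984.
\bibitem[Lo1]{Lo1} I. Losev, \emph{Localization theorems for quantized symplectic resolutions}, arXiv:2103.11193.
\bibitem[Lo2]{Lo2} I. Losev, \emph{Representation theory of quantized Gieseker varieties, I}, arXiv:1611.08470.
\bibitem[Lu1]{Lu1} G. Lusztig, \emph{Quivers, perverse sheaves, and quantized enveloping algebras}, J. Amer. Math. Soc. 4 (1991).
\bibitem[Lu2]{Lu2} G. Lusztig, \emph{Introduction to Quantum Groups}, Birkh\"auser, 1993.
\bibitem[Maf]{Maf} A. Maffei, \emph{A remark on quiver varieties and Weyl groups}, Ann. Sc. Norm. Super. Pisa 1 (2002).
\bibitem[Mat]{Mat} O. Mathieu, \emph{Filtrations of $B$-modules}, Duke Math. J. 59 (1989).
\bibitem[MN1]{MN1} K. McGerty and T. Nevins, \emph{Morse decomposition for $\D$-module categories on stacks}, arXiv preprint, 2014.
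\bibitem[MN2]{MN2} K. McGerty and T. Nevins, \emph{Compatibility of $t$-structures for quantum symplectic resolutions}, Duke Math. J. 165 (2016).
\bibitem[MN3]{MN3} K. McGerty and T. Nevins, \emph{Kirwan surjectivity for quiver varieties}, Invent. Math. 212 (2018).
\bibitem[MP]{MP} D. Mili\v ci\'c and P. Pand\v zi\'c, \emph{Equivariant derived categories, Zuckerman functors and localization}, Progr. Math. 158, Birkh\"auser, 1998.
\bibitem[Mo]{Mo} T. Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque 340 (2011).
\bibitem[Na]{Na} H. Nakajima, \emph{Instantons on ALE spaces, quiver varieties, and Kac--Moody algebras}, Duke Math. J. 76 (1994).
\bibitem[Po]{Po} P. Polo, \emph{Vari\'et\'es de Schubert et excellentes filtrations}, Ast\'erisque 173--174 (1989).
\end{thebibliography}

\end{document}
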